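\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Aut}{\mathop{\mathrm{Aut}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Hamilton decompositions of arc-transitive graphs\\ and of regular graphs without small cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{Hamilton decomposition} of a regular graph is a partition of its edges into Hamilton cycles and at most one perfect matching. We prove that every connected arc-transitive, vertex-primitive or distance-regular graph has one, provided that its valency is at least a fixed power of the logarithm of its order. We also describe the structure of the vertex-transitive exceptions. These results follow from a theorem that assumes neither symmetry nor expansion: a regular graph of polylogarithmic valency with no Hamilton decomposition has a small essential edge cut, in the graph itself or in its bipartite double.
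\end{abstract}

\section{Introduction}

A \emph{Hamilton decomposition} of a regular graph of valency $d$ is a partition of the edge set into $\lfloor d/2\rfloor$ Hamilton cycles and, if $d$ is odd, one perfect matching. For even $d$ it is an isomorphic factorisation with as many connected regular factors as possible. For a graph of even order it can be refined to a $1$-factorisation.

Which isomorphic decompositions does the symmetry of a graph force? Devillers, Giudici, Li and Praeger \cite{DGLP} determined the decompositions of the Johnson graphs $J(n,k)$ whose parts are permuted primitively by an arc-transitive group. Such decompositions correspond to maximal overgroups of an edge stabiliser, and so they are scarce. For instance, when the group is $S_n$ and $n>6$, each part is a disjoint union of cliques \cite[Theorem 4.2]{DGLP}. Here we keep the symmetry of the graph but do not ask the group to permute the parts, and we consider all arc-transitive graphs at once.

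Hamilton decompositions are known for particular symmetric families, including the complete graphs \cite{walecki}, the Paley graphs \cite{paley} and, through line graphs \cite{BHMS}, the graphs $J(n,2)$. Wagon conjectured that they exist for all but finitely many connected vertex-transitive graphs. Bryant and Dean \cite{BD} disproved this with examples of arbitrarily large valency. The main general existence theorem, due to K\"uhn and Osthus \cite{KO1,KO2}, applies to robust expanders whose valency is linear in the number $N$ of vertices.

There has been much recent work on finding a single cycle, which is the subject of the Lov\'asz conjecture. Large connected vertex-transitive graphs of linear valency are Hamiltonian \cite{CHM}, as are large connected Cayley graphs of valency at least $N^{1-c}$ \cite{BDMP}. For polylogarithmic valency, Brada\v{c} and Janzer \cite{BJ} find Hamilton cycles under an expansion hypothesis, and Christoph, Hunter and Sudakov \cite{CHS} find cycles of length $(1-o(1))N$ in connected vertex-transitive graphs. An arc-transitive graph need not expand: its diameter can be of order $N/d$.

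In this paper we obtain exact decompositions at polylogarithmic valency. Graphs are finite and simple, and logarithms are natural.

\begin{theorem}\label{thm:sym}
There is a constant $C$ with the following property. Let $\Gamma$ be a connected regular graph with $N\geq3$ vertices and valency $d\geq10^4\kappa$, where $\kappa=(\log N)^C$. If $\Gamma$ is edge-transitive or distance-regular, then $\Gamma$ has a Hamilton decomposition. If $G\leqslant\Aut(\Gamma)$ is vertex-transitive, then one of the following holds:
\begin{enumerate}
\item $\Gamma$ has a Hamilton decomposition;
\item $G$ preserves a partition of the vertices into at least two blocks of size at most $5\kappa d$, and each vertex has fewer than $200\kappa$ neighbours outside its block;
\item $G$ preserves a partition of the vertices into two blocks of size at most $5\kappa d$, and each vertex has at least one but fewer than $200\kappa$ neighbours inside its block.
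\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:families}
The following graphs have Hamilton decompositions:
\begin{enumerate}
\item every connected vertex-transitive graph with $N\geq 3$ vertices and valency at least $10^4(\log N)^C$ which is arc-transitive, or vertex-primitive, or has no $4$-cycle;
\item all but finitely many Johnson graphs $J(n,k)$ with $k\leq n^{1/(2C)}$, and all but finitely many Grassmann graphs;
\item all but finitely many distance-regular graphs of any given diameter.
\end{enumerate}
\end{corollary}

Part (3) proves, up to finitely many exceptions, the conjecture of Cioab\u{a}, Guo and Haemers \cite{CGH} that connected strongly regular graphs of even order other than the Petersen graph are $1$-factorisable.

Symmetry is used only to exclude small cuts. For a set $S$ of vertices, the \emph{cut} $\partial S$ is the set of edges with exactly one end in $S$. A cut in a graph of valency $d$ is \emph{essential} if each side has more than $d/2$ vertices. The \emph{bipartite double} of $\Gamma$ has two copies $v^+,v^-$ of each vertex $v$, with $u^+$ adjacent to $v^-$ when $u$ is adjacent to $v$. We write $\widetilde\Gamma$ for $\Gamma$ itself if $\Gamma$ is bipartite, and for its bipartite double otherwise.

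\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property. Let $\Gamma$ be a regular graph with $N\geq3$ vertices and valency $d\geq(\log N)^C$. If every essential cut of $\widetilde\Gamma$ has at least $d(\log N)^C$ edges, then $\Gamma$ has a Hamilton decomposition.
\end{theorem}

The bound on a cut does not grow with the size of its sides. It cannot be lowered to $d$ (Example \ref{eg:BD}), so it is best possible up to the logarithmic factor. We do not optimise $C$. Our results say nothing about graphs of smaller valency, such as $J(2k,k)$.

Theorem \ref{thm:sym} is deduced in Section \ref{sec:sym}, and the rest of the paper proves Theorem \ref{thm:main}. As in \cite{KO1}, we use blow-ups of cycles and prepare switches that merge cycles at the end. The substitute for expansion is Lemma \ref{lem:approx}, which approximates all cuts by a family small enough for a union bound over random \emph{vertex} labels. With it we split the whole edge set into exactly regular blow-ups of a cycle (Section \ref{sec:pieces}). We then place the switches along random paths (Sections \ref{sec:paths} and \ref{sec:switch}).

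\section{Symmetric graphs}\label{sec:sym}

We begin with an instance of the construction in \cite{BD}.

\begin{example}\label{eg:BD}
Let $s\geq4$. Replace each edge of the Petersen graph by $s$ parallel edges, and then each vertex by a clique on its $3s$ edge ends. The result is vertex-transitive, with $30s$ vertices and valency $d=3s$. Since the Petersen graph is not Hamiltonian, a Hamilton cycle uses at least $11$ of the $15s$ edges between cliques. As $15s/11<\lfloor 3s/2\rfloor$, there is no Hamilton decomposition. Thus case (2) of Theorem \ref{thm:sym} is needed. The bipartite double is connected and vertex-transitive, so it is $d$-edge-connected \cite[Section 3.3]{GR}.
\end{example}

Let $\Sigma$ be a connected graph of valency $d$ on $n$ vertices. Let $P$ be its adjacency matrix divided by $d$, let $L=d(I-P)$, and let $L^\dagger$ be the pseudoinverse of $L$. For an edge $uv$ put
$$r(uv)=(1_u-1_v)^TPL^\dagger P(1_u-1_v).$$
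As in Foster's theorem on effective resistances, the sum of $r$ over all edges is a trace, namely $\mathrm{tr}(PL^\dagger PL)\leq\mathrm{tr}(P^2)=n/d$.

\begin{lemma}\label{lem:short}
Suppose that $\sum_{v\sim u}r(uv)$ does not depend on $u$, and that $\Sigma$ has an essential cut with fewer than $\kappa d$ edges, where $\kappa\leq d/10^4$. Call an edge \emph{long} if $r>1/(100\kappa d)$. Then each vertex is on fewer than $200\kappa$ long edges, and some nonempty cut consists of at most $5\kappa d$ edges, all of them long.
\end{lemma}
\begin{proof}
The sum at each vertex is at most $2/d$, which gives the first claim. Let $\partial S$ be the given cut and $g=P1_S$. By Cauchy--Schwarz, $|g(u)-g(v)|^2\leq r(uv)|\partial S|$, so $g$ changes by at most $1/10$ along an edge that is not long. Also $\|g-1_S\|_1=2|\partial S|/d<2\kappa$, so $|g-1_S|>1/10$ at fewer than $20\kappa$ vertices. Every vertex is joined to a vertex other than these by an edge that is not long. Hence $g$ is everywhere within $1/5$ of $0$ or $1$, and only long edges leave $S'=\{v\mid g(v)>1/2\}$. Finally, $S'$ differs from $S$ in fewer than $4\kappa$ vertices. So it is nonempty and proper, and $|\partial S'|\leq5\kappa d$.
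\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
Suppose that $\Gamma$ has no Hamilton decomposition. By Theorem \ref{thm:main}, the connected graph $\Sigma=\widetilde\Gamma$ has an essential cut with fewer than $\kappa d$ edges. If $\Gamma$ is not bipartite, then $\Sigma$ admits $\Aut(\Gamma)$ and also the \emph{swap}, which interchanges $v^+$ and $v^-$ for all $v$.

If $\Gamma$ is edge-transitive then so is $\Sigma$, and $r$ is constant. If $\Gamma$ is distance-regular then each power of $P$ is constant on the diagonal and constant on the edges of $\Sigma$. Since $PL^\dagger P$ is a polynomial in $P$, again $r$ is constant. In both cases the two conclusions of Lemma \ref{lem:short} contradict each other.

Now let $G$ be vertex-transitive. Then $\Sigma$ is vertex-transitive and Lemma \ref{lem:short} applies. We use the standard argument with atoms \cite[Section 3.3]{GR}. Among the nonempty proper sets $A$ such that all edges of $\partial A$ are long, minimise first $|\partial A|$ and then $|A|$. If an image $A'$ of $A$ under an automorphism meets $A$, then $A\cup A'$ is proper, and
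$$|\partial(A\cap A')|+|\partial(A\cup A')|\leq2|\partial A|$$
forces $A'=A$. So $A$ is a block of imprimitivity. Each of its vertices is therefore on an edge of $\partial A$, and $|A|\leq5\kappa d$.

If $\Gamma$ is bipartite we have case (2). Otherwise the images of $A$ project onto the parts of a $G$-invariant partition of $V\Gamma$, and we have case (2) unless there is only one part. In that event the swap maps $A$ to its complement, and the sets $\{v\mid v^+\in A\}$ and $\{v\mid v^-\in A\}$ are as in case (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
In cases (2) and (3) of Theorem \ref{thm:sym} the group is imprimitive. Moreover, more than $d^2/2>5\kappa d$ paths of length two from a given vertex end in its block, so there is a $4$-cycle. This proves (1). The other graphs are distance-regular, so we need only check the valency. For $J(n,k)$ we have $d=k(n-k)$ and $\log N\leq k\log n$. For Grassmann graphs $\log N=O(\log^2d)$, and for bounded diameter $\log N=O(\log d)$.
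\end{proof}

\section{General results on cuts}\label{sec:cuts}

From now on $\Gamma$ satisfies the hypotheses of Theorem \ref{thm:main} and $\Sigma=\widetilde\Gamma$. We call the two sides of $\Sigma$ positive and negative, and write $S^+,S^-$ for the corresponding parts of a set $S$. If $\Gamma$ is bipartite, each vertex $v$ has just one copy, $v^+$ or $v^-$. The symmetric difference of sets is denoted by $\ominus$.

We may assume that $N$ is large. Indeed, once the theorem holds for some $C$ and all $N\geq N_0$, we can increase $C$ so that $N>d\geq(\log N)^C$ implies $N\geq N_0$. Put
$$\lambda=\log N,\qquad K=\lambda^{C/2},\qquad \eta=10^{-3},$$
so that $d\geq K^2$. We write $x\preceq y$ if $x\leq\lambda^ay$ for an absolute constant $a$ \emph{that does not depend on $C$}. Only finitely many such constants occur, and $C$ is chosen last. An event holds \emph{with high probability} if it fails with probability $\exp(-\Omega(\lambda^2))$. We freely intersect $N^{O(1)}$ such events.

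We use Chernoff's bounds and McDiarmid's inequality \cite{McD}. The latter says that a function of independent variables, which the $i$th variable can change by at most $c_i$, deviates from its mean by $x$ or more with probability at most $2\exp(-2x^2/\sum c_i^2)$.

We also use the theorem of Karger and Stein \cite{KS} that a multigraph on $n$ vertices with edge-connectivity $k>0$ has at most $n^{2j}$ cuts of size at most $jk$, for each positive integer $j$. Summing over $j$ gives
\begin{equation}\label{eq:karger}
\sum_{\emptyset\neq S\subsetneq V}e^{-\theta|\partial S|}\leq e^{-\lambda^2/2}\qquad\text{if $n\leq2N$ and $\theta k\geq\lambda^2$.}
\end{equation}
This permits a union bound over all cuts when edges are chosen at random. It does not suffice for random vertices, since one vertex can carry a whole minimum cut.

\begin{definition}
A subgraph $J$ of $\Sigma$ is \emph{robust} if its degrees lie between $\Delta/2$ and $\Delta$ for some $\Delta\succeq d$, and
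$$|\partial_JS|\succeq d\min\{|S|,\,|VJ\setminus S|,\,K\}\qquad\text{for all }S\subseteq VJ.$$
\end{definition}

A set $S$ of at most $d/2$ vertices of $\Sigma$ has $|\partial S|\geq d|S|/2$, so $\Sigma$ is robust. In the same way, a robust $\Delta$-regular graph has edge-connectivity at least $\Delta/2$.

\begin{lemma}\label{lem:approx}
Let $J$ be robust. For each $v\in VJ$ let $D(v)$ be a set of $\succeq d$ neighbours of $v$ in $\Sigma$, and suppose that a vertex lying in one of these sets lies in $\succeq d$ of them. Then there is a family $\F$ of subsets of $VJ$ with the following properties.
\begin{enumerate}
\item Each $S'\in\F$ has $|\partial_JS'|\succeq dK$, and
$$\sum_{S'\in\F}\exp\Big(-\frac{|\partial_JS'|}{d\sqrt K}\Big)\leq e^{-\lambda^2/3}.$$
\item For all $S\subseteq V\Sigma$ and $W\subseteq VJ$ there is $S'\in\F\cup\{\emptyset,VJ\}$ with
$$|(S\ominus S')\cap W|\leq3\sum_{v\in W}\frac{|\{u\in D(v)\mid uv\in\partial_\Sigma S\}|}{|D(v)|}.$$
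\end{enumerate}
\end{lemma}
\begin{proof}
Make each vertex of $\bigcup D(v)$ a \emph{centre} independently with probability $1/K$. Then let each $v\in VJ$ choose a uniformly random centre $\pi(v)$ in $D(v)$, or a uniformly random element of $D(v)$ if it contains no centre. By symmetry $\pi(v)$ is uniform on $D(v)$. With high probability each $D(v)$ contains between $1$ and $2d/K$ centres. Given this, with high probability every nonempty fibre of $\pi$ has size $\succeq K$. Call $\pi$ \emph{good} if this last property holds.

For given $S$ and $W$, the sum in (2) is the expectation of $|(S\ominus\pi^{-1}(S))\cap W|$. So with probability at least $1/2$ the map $\pi$ is good and $S'=\pi^{-1}(S)$ satisfies the inequality in (2). There are at most $2^{4N}$ pairs $(S,W)$. Making $5N$ independent trials, we see that some collection of at most $5N$ good maps serves every pair.

Let $\F$ consist of the nonempty proper sets that are unions of fibres of one of these maps. Contracting the fibres of a good map turns $J$ into a multigraph whose nonempty proper vertex sets all have cuts of size $\succeq dK$. Now (1) follows from \eqref{eq:karger}.
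\end{proof}

Write $\F(J)$ for the family obtained when $D(v)$ is the neighbourhood of $v$ in $J$. Taking $W=VJ$, we see that each $S\subseteq VJ$ has an \emph{approximation} $S'\in\F(J)\cup\{\emptyset,VJ\}$ with
\begin{equation}\label{eq:approx}
|S\ominus S'|\leq12|\partial_JS|/\Delta\qquad\text{and hence}\qquad|\partial_JS'|\leq13|\partial_JS|.
\end{equation}

For the rest of this section, cuts and neighbours are taken in a robust graph $J$. Let $\partial_S(x)$ be the number of edges of $\partial S$ at $x$. A set $X$ of vertices is \emph{thin} if each vertex has at most $\eta\Delta$ neighbours in $X$, and $\sum_{x\in X}\partial_{S'}(x)\leq\eta|\partial S'|$ for all $S'\in\F(J)$. A matching $M$ is \emph{thin} if its vertex set is thin and $\Delta|M\cap\partial S'|\leq\eta|\partial S'|$ for all $S'\in\F(J)$.

\begin{lemma}\label{lem:thin}
Let $X$ be thin and $T\subseteq VJ\setminus X$. Choose $S$ with $S\setminus X=T$ and $|\partial S|$ least, and let $S'$ be its approximation. Then at most $25\eta|\partial S|$ edges of $\partial S$ meet $X$, and $\Delta|X\cap(S\ominus S')|\leq100\eta|\partial S|$.
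\end{lemma}
\begin{proof}
For $x\in X$ let $w(x)$ be $\partial_{S'}(x)$ plus the number of neighbours of $x$ in $S\ominus S'$. By thinness and \eqref{eq:approx}, $\sum_{x\in X}w(x)\leq25\eta|\partial S|$. By minimality, $\partial_S(x)$ is the smaller of the numbers of neighbours of $x$ inside and outside $S$. Hence $\partial_S(x)\leq w(x)$, which proves the first claim.

At least $\Delta/4$ neighbours of $x$ lie on the same side of $\partial S$ as $x$. If $x\in S\ominus S'$, each of them is counted in $w(x)$. This proves the second claim.
\end{proof}

\begin{lemma}\label{lem:complete}
Let $J$ be robust and $\Delta$-regular, and let $r\leq2\Delta/\lambda^3$. Then any edge-disjoint thin matchings $M_1,\ldots,M_r$ extend to edge-disjoint perfect matchings of $J$.
\end{lemma}
\begin{proof}
Give each edge outside $M=\bigcup M_i$ an independent uniform number in $\{1,\ldots,r\}$. Fix $i$ and let $X$ be the vertex set of $M_i$. By Hall's theorem it suffices to show that, with high probability, for every $T\subseteq VJ\setminus X$ with $|T^+|>|T^-|$ some edge numbered $i$ joins $T^+$ to a vertex outside $T\cup X$.

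Take $S$ and $S'$ as in Lemma \ref{lem:thin}. Note that $S$ is nonempty and proper, and determines $T$. That lemma and \eqref{eq:approx} give $\Delta|M_i\cap\partial S|\leq113\eta|\partial S|$. Since $|S^+|-|S^-|\geq-|M_i\cap\partial S|$, the number of edges of $\partial S$ with an end in $S^+$ is
$$\tfrac12\big(|\partial S|+\Delta(|S^+|-|S^-|)\big)\geq\tfrac12(1-113\eta)|\partial S|.$$
At most $25\eta|\partial S|$ of them meet $X$. At most $|M\cap\partial S'|+r|S\ominus S'|=o(|\partial S|)$ of them lie in $M$. So at least $|\partial S|/3$ suitable edges remain, and the probability that none is numbered $i$ is at most $\exp(-|\partial S|/3r)$. Now apply \eqref{eq:karger}.
\end{proof}

\section{Regular pieces}\label{sec:pieces}

Let $q$ be an even integer within $2$ of $\lambda^{30}$, and put
$$m=q^3,\qquad t=\frac d{4m},\qquad\eps=\frac\lambda q,\qquad p=\begin{cases}2/q&\text{if $\Gamma$ is bipartite,}\\1/q&\text{otherwise.}\end{cases}$$
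The \emph{labels} are $0,\ldots,q-1$. Let $O_1,O_2$ be two cycles through all the labels, each alternating between even and odd labels and each having one distinguished \emph{closing} edge. They are arbitrary for now and will be specified in Construction \ref{con:zones}.

\begin{construction}\label{con:cells}
Choose $Z\subseteq V\Gamma$ with $|Z|<q$ and $|Z|\equiv N\pmod q$. If $N$ is even, take $Z$ to be the vertex set of a matching $M_0$.

Keep each edge of $\Sigma$ with probability $\lambda^3/d$. By \eqref{eq:karger}, some outcome is connected and has at most $2\lambda^3|\partial S|/d$ edges in each cut $\partial S$. Take a closed walk that traverses each edge of one of its spanning trees twice. If $\Gamma$ is not bipartite, list the vertices $v\notin Z$ in the order in which the walk first meets $v^+$. If $\Gamma$ is bipartite, make one such list for each side. Then, using the swap if necessary, for every $S\subseteq V\Sigma$ and either sign,
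\begin{equation}\label{eq:list}
\#\{\text{consecutive entries $u,v$ with $u^\pm,v^\pm$ separated by $S$}\}\preceq|\partial S|/d.
\end{equation}
Divide each list into intervals, called \emph{cells}, whose sizes are multiples of $1/p$ between $q^4$ and $2q^4$.
\end{construction}

\begin{construction}\label{con:pieces}
If $\Gamma$ is bipartite, permit the even labels on its positive side and the odd labels on its negative side. Otherwise permit all labels everywhere. Independently for each $h\in\{1,\ldots,m\}$ and each cell, label the cell uniformly at random subject to using every permitted label equally often. Let $U^h_a$ be the set of vertices with label $a$ in the $h$th labelling. These sets all have the same size.

For each $h$, each $o\in\{1,2\}$ and each edge $ab$ of $O_o$ we build a bipartite graph between $U^h_a$ and $U^h_b$, the \emph{piece} $(h,o,ab)$. If $ab$ is closing, the piece also contains two \emph{ports} for each $z\in Z$. Both are on the side of $z$ if $\Gamma$ is bipartite, and there is one on each side otherwise. Thus the two sides still have equal size. We view the other pieces as subgraphs of $\Sigma$, with the even label on the positive side.

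Choose integers $t_{h,o}$, as equal as possible, with sum $\lfloor d/2\rfloor$. The \emph{target} of the piece $(h,o,ab)$ is $t_{h,o}$, with one exception. If $d$ is odd, we set $M_0$ aside and add $1$ to the targets of the pieces $(1,1,ab)$, where $ab$ runs over the perfect matching of $O_1$ avoiding its closing edge. All targets are within $3$ of $t$, and the targets of the $4m$ pieces at a vertex outside $Z$ sum to $d$.

Each edge not meeting $Z$ independently chooses a uniform $o\in\{1,2\}$, a uniform ordering of the labellings, and a \emph{mark}. The mark is $0$ with probability $1/2$ and is otherwise a uniform pair $(h',o')$. The edge is put into the piece $(h,o,ab)$, where $h$ is the first labelling in which the labels $a,b$ of its ends are adjacent in $O_o$, if there is one. The edges of a piece with mark $0$ form its \emph{core}. They will never be moved.
\end{construction}

\begin{lemma}\label{lem:basic}
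With high probability the labellings have the following properties.
\begin{enumerate}
\item For each edge not meeting $Z$ and each $o$, the labels of its ends are adjacent in $O_o$ in $(1+O(\eps))2pm$ labellings.
\item For any three labellings, each cell contains a vertex with any given triple of permitted labels.
\item The edges that meet $Z$ and are not set aside can be put into the closing pieces so that every port has its target degree, and no piece has two edges with both ends in $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (2) follow from Chernoff's bounds for binomial and hypergeometric variables. For (3), first put the fewer than $q^2$ edges inside $Z$ into distinct closing pieces. Fix $z\in Z$. The remaining demand of its $4m$ ports equals its number of neighbours outside $Z$. Such a neighbour suits a port if it lies on the opposite side of that piece.

A set of $j$ ports, $1\leq j<4m$, involves at least $j/4$ labellings. A given neighbour therefore suits one of them with probability at least $1-e^{-j/4q}$. By concavity this is at least $(j+\frac12)/4m$. By Chernoff's bound and a union bound over the $2^{4m}$ sets, with high probability each such set is suited by at least $(j+\frac14)t$ neighbours, which exceeds its demand. Also, with high probability every neighbour suits some port. Hall's theorem completes the proof.
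\end{proof}

We place the edges meeting $Z$ as in (3). By (1), every edge not set aside is now in a piece. Moreover, given the labellings, the edges between $U^h_a$ and $U^h_b$ lie in the core of $(h,o,ab)$ independently, each with probability
\begin{equation}\label{eq:core}
(1+O(\eps))/(8mp).
\end{equation}

The next lemma shows that the label classes inherit the cuts of $\Sigma$. It is proved by exposing the labels in two rounds. For other results on connectivity under vertex sampling see \cite{CGGHK,CHS}.

\begin{lemma}\label{lem:trace}
Let $A$ and $B$ be disjoint vertex sets, each defined by prescribing the labels in the same one or two labellings. If $\Gamma$ is bipartite, suppose that the labels are even for $A$ and odd for $B$. Let $I$ be the subgraph of $\Sigma$ induced on the positive copy of $A$ and the negative copy of $B$. With high probability, every $T\subseteq VI$ equals $S\cap VI$ for some $S\subseteq V\Sigma$ with $|\partial_\Sigma S|\preceq|\partial_IT|$.
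\end{lemma}
\begin{proof}
Before choosing any labels, select each cell with probability $\eta/10$, and let $X$ consist of all copies of vertices in selected cells. A cell meets $\preceq d$ edges. So by Chernoff's bound and Lemma \ref{lem:approx}(1) we may fix the selection so that $X$ is thin in $\Sigma$ and every vertex has $\succeq d$ neighbours in $X$. By Lemma \ref{lem:thin}, each vertex set of $J=\Sigma-X$ extends to a vertex set of $\Sigma$ whose cut is at most twice as large. In particular $J$ is robust.

Reveal the labels of the selected cells. For $v\in VJ$ let $D(v)$ be the set of neighbours of $v$ in $X\cap VI$. With high probability these sets satisfy the hypotheses of Lemma \ref{lem:approx}. Let $\F$ be the resulting family.

Now reveal the other labels and put $W=VI\setminus X$. With high probability every vertex of $\Sigma$ has $\succeq d$ neighbours in $W$. Let $S'\in\F$. At most $2qd=o(|\partial_JS'|)$ edges of $\partial_JS'$ meet $Z$, and each of the others lies in $I$ with probability $\succeq1$. Relabelling a cell changes $|EI\cap\partial_JS'|$ by at most the number of edges of $\partial_JS'$ meeting that cell. The squares of these numbers have sum $\preceq d|\partial_JS'|$. So by McDiarmid's inequality and Lemma \ref{lem:approx}(1), with high probability
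$$|\partial_JS'|\preceq|EI\cap\partial_JS'|\qquad\text{for all }S'\in\F.$$

Given $T$, Lemma \ref{lem:approx}(2) supplies $S'$ with $|(T\ominus S')\cap W|\preceq|\partial_IT|/d$. Then $|EI\cap\partial_JS'|\preceq|\partial_IT|$, and hence $|\partial_JS'|\preceq|\partial_IT|$. Alter $S'$ to agree with $T$ on $W$, and extend it to $\Sigma$ as in the first paragraph. The resulting set $S$ has $|\partial_\Sigma S|\preceq|\partial_IT|$. If $S$ and $T$ disagree at $x\in X\cap VI$, then every edge from $x$ to $W$ lies in $\partial_\Sigma S$ or $\partial_IT$. There are therefore $\preceq|\partial_IT|/d$ such vertices, and we alter $S$ at these too.
\end{proof}

It remains to correct the degrees. For functions $f,f'$ on $V\Gamma$ that vanish on $Z$, put
$$[f,f';S]=\sum_{v^+\in S}f(v)-\sum_{v^-\in S}f'(v).$$
The pair $(f,f')$ is \emph{negligible} if $|[f,f';S]|\preceq K^{-1/5}|\partial S|$ for all $S\subseteq V\Sigma$. We record three facts.
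\begin{itemize}
\item[(N1)] A signed sum of $\preceq1$ negligible pairs is negligible.
\item[(N2)] If $\Gamma$ is not bipartite and $(f,f')$ is negligible, then so is $(f',f)$.
\item[(N3)] If $f$ sums to zero on each list, and its partial sums along the lists have absolute value $\preceq dK^{-1/3}$, then $(f,0)$ and $(0,f)$ are negligible.
\end{itemize}
Here (N2) follows by applying the swap, and (N3) follows from \eqref{eq:list} by summation by parts.

A \emph{type} is a tuple $\sigma=(h,o,a,b)$ with $ab$ an edge of $O_o$. Its \emph{reverse} is $\bar\sigma=(h,o,b,a)$, and it is \emph{positive} if $a$ is even. A vertex $v$ \emph{has type} $\sigma$ if $v\in U^h_a$. In that case let $\err_\sigma(v)$ be its degree in the piece $(h,o,ab)$ minus the target, and otherwise let $\err_\sigma(v)=0$. Note that $\sum_\sigma\err_\sigma(v)=0$.

\begin{lemma}\label{lem:noise}
With high probability $|\err_\sigma(v)|\leq dK^{-1/3}$ for all $\sigma$ and $v$, and $(\err_\sigma,\err_{\bar\sigma})$ is negligible for every positive $\sigma$.
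\end{lemma}
\begin{proof}
An edge not meeting $Z$ is left out of all pieces with probability at most $e^{-q}$. Given the labels of the cell of $v$, an edge from $v$ to another cell is equally likely to be put into each of the $4m$ pieces at $v$. The first claim follows from McDiarmid's inequality.

Let $\sigma=(h,o,a,b)$ be positive, with target $t'$. The quantity $[\err_\sigma,\err_{\bar\sigma};S]$ vanishes for $S=\emptyset$. It also vanishes for $S=V\Sigma$, because the sides of the piece have equal size and the ports have no error. By the first claim and \eqref{eq:approx}, it is enough to consider $S\in\F(\Sigma)$.

Count an edge of $\partial S$ with sign $+$ if its end in $S$ is positive, and with sign $-$ otherwise. With $s=|S^+|-|S^-|$, the signed count of all of $\partial S$ is $ds$, so $|s|\leq|\partial S|/d$. We have
$$[\err_\sigma,\err_{\bar\sigma};S]=Y_1-t'Y_2+O(qd),$$
where $Y_1$ is the signed count of the edges of the piece that lie in $\partial S$ and do not meet $Z$, and $Y_2=[1_{U^h_a},1_{U^h_b};S]$. By symmetry among the pieces, each edge of $\Sigma$ not meeting $Z$ belongs to this piece with probability $p/4m+O(e^{-q})$. Thus $\mathbb EY_1=pts+O(qd)$ and $\mathbb EY_2=ps+O(q)$. Since $|\partial S|\succeq dK$, both $|\mathbb E(Y_1-t'Y_2)|$ and the term $O(qd)$ are $\preceq|\partial S|/K$.

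The labels of a cell affect $Y_1$ only through the edges of $\partial S$ meeting the cell. The choices of an edge affect $Y_1$ only if a copy of that edge is in $\partial S$. A cell affects $Y_2$ only if $S$ splits one of its copies, and by \eqref{eq:list} there are $\preceq|\partial S|/d$ such cells. So McDiarmid's inequality applies to $Y_1-t'Y_2$ with $\sum c_i^2\preceq d|\partial S|$. A deviation of $K^{-1/5}|\partial S|$ therefore has probability at most $2\exp(-|\partial S|/(d\sqrt K))$, and Lemma \ref{lem:approx}(1) completes the proof.
\end{proof}

\begin{proposition}\label{prop:regular}
With high probability, edges outside the cores can be moved between pieces so that every piece is regular of its target valency. Each piece that is not closing is then robust.
\end{proposition}
\begin{proof}
Let $\mathcal K$ be the graph whose vertices are the types, two types being adjacent if they belong to different labellings. If $\Gamma$ is bipartite, we also require that both or neither be positive. Each component of $\mathcal K$ is complete $m$-partite.

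\emph{Exchanging edges.} Let $\sigma\tau$ be an edge of $\mathcal K$ with $\sigma$ positive. Define $I$ as in Lemma \ref{lem:trace}, where $A$ is the set of vertices having both types $\sigma,\tau$ and $B$ is the set having both types $\bar\sigma,\bar\tau$. If an edge of $I$ lies in the piece of $\sigma$ and is marked with the first two entries of $\tau$, direct it from $A$ to $B$. If this holds with $\sigma$ and $\tau$ interchanged, direct it from $B$ to $A$. Given the labellings, the edges are independent and receive each direction with probability $\succeq1$. By Lemma \ref{lem:trace}, $I$ has edge-connectivity $\succeq d$. So by \eqref{eq:karger}, with high probability $\succeq|\partial_IT|$ arcs leave each $T\subseteq VI$.

Let $(f,f')$ be a negligible pair of integer functions supported on $A$ and $B$ respectively. By Lemma \ref{lem:trace}, $|[f,f';T]|\preceq K^{-1/5}|\partial_IT|$ for all $T\subseteq VI$. By the max-flow min-cut theorem, some set of arcs has net outflow $f(v)$ at each $v\in A$ and net inflow $f'(v)$ at each $v\in B$. Move each of these edges to the other of the two pieces. This subtracts $(f,f')$ from $(\err_\sigma,\err_{\bar\sigma})$ and adds it to $(\err_\tau,\err_{\bar\tau})$. Different pairs $\{\sigma\tau,\bar\sigma\bar\tau\}$ of edges of $\mathcal K$ use disjoint sets of edges of $\Gamma$, so we may make one such exchange for each pair.

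It therefore suffices to find, for each $v\notin Z$, an integer flow $c_v$ in the subgraph of $\mathcal K$ induced on the types of $v$, such that
\begin{itemize}
\item[(a)] the net outflow of $c_v$ at $\sigma$ is $\err_\sigma(v)$, and
\item[(b)] for each edge $\sigma\tau$ with $\sigma$ positive, the functions $v\mapsto c_v(\sigma,\tau)$ and $v\mapsto c_v(\bar\sigma,\bar\tau)$ form a negligible pair.
\end{itemize}

\emph{Flows in the whole of $\mathcal K$.} We first find flows $\hat c_v$ satisfying (a) and (b) with no restriction on the types used. Fix a positive type $\sigma_0$. For each positive $\sigma$ fix a path of positive types from $\sigma$ to $\sigma_0$. Send $\err_\sigma(v)$ along it, and send $\err_{\bar\sigma}(v)$ along the path of reverse types from $\bar\sigma$ to $\bar\sigma_0$. It remains to send $g(v)$ from $\sigma_0$ to $\bar\sigma_0$, where $g$ is the sum of $\err_\sigma$ over the positive $\sigma$.

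If $\Gamma$ is bipartite then $g=0$. Otherwise $(g,-g)$ is negligible by (N1), and in particular $g$ has sum zero. Write $g=g'+g''$, where each partial sum of $g'$ along the list is half that of $g$, rounded down. By (N3), $(g',-g'')$ is negligible. Send $g'(v)$ along a fixed path from $\sigma_0$ to $\bar\sigma_0$, and send $-g''(v)$ along the path of reverse types from $\bar\sigma_0$ to $\sigma_0$. Now (a) holds, and (b) follows from Lemma \ref{lem:noise}, (N1) and (N2).

\emph{Restricting the types.} The types of $v$ induce a connected graph. So there are integer flows $c_v$ on them that satisfy (a) and have entries of absolute value $\preceq dK^{-1/3}$. For each cell, the sum of $\hat c_v-c_v$ over the cell is an integer circulation on the types permitted there. In a complete multipartite graph with at least three parts, triangles generate the integer cycle space: there is a spanning tree each of whose fundamental cycles is a sum of at most four oriented triangles. Thus our circulation is an integer combination of triangles, with coefficients of absolute value $\preceq dK^{-1/3}$.

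By Lemma \ref{lem:basic}(2), for each triangle some vertex $v$ of the cell has all three of its types. Add the corresponding multiple of the triangle to $c_v$. This preserves (a), and now $c_v-\hat c_v$ sums to zero on every cell. Hence (b) follows from (N3).

Finally, apply Lemma \ref{lem:trace} to the two sides of a piece that is not closing. By \eqref{eq:core} and \eqref{eq:karger}, with high probability its core contains a proportion $\succeq1$ of every cut of $I$. Since $\Sigma$ is robust, so is the piece.
\end{proof}

From now on the pieces are the regular graphs given by Proposition \ref{prop:regular}.

\section{Paths in the pieces}\label{sec:paths}

In this section we fix a labelling and consider only pieces that are not closing. We write $U_a$ for the set of vertices with label $a$, placed on the side of $\Sigma$ given by the parity of $a$. The following construction, which does not depend on the labels, uses an extraction argument of the kind introduced in \cite{KSz}.

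\begin{construction}\label{con:expanders}
Suppose that $\Sigma$ has a subgraph of average degree at least $d/100$. Put $\phi(n)=n\log(2Nn)$, and choose an induced subgraph $H$ maximising $\alpha=|EH|/\phi(|VH|)$. Then $\alpha\geq d/(400\log2N)$. Comparing $H$ with its subgraphs shows that its minimum degree is at least $\alpha\log2N\geq d/400$, and that $|\partial_HS|\geq\alpha|S|\log2$ whenever $|S|\leq|VH|/2$.

Delete the vertices of $H$ and repeat for as long as possible. We call the graphs obtained the \emph{expanders}, and the remaining vertices \emph{light}. The graph induced on the light vertices has no subgraph of average degree $d/100$ or more. So we can orient it with all out-degrees at most $d/100$.
\end{construction}

\begin{lemma}\label{lem:hit}
With high probability the following holds. A random walk that starts at any vertex and takes uniform steps in $j$ prescribed consecutive pieces meets only light vertices with probability at most $(3/4)^j\sqrt N$.
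\end{lemma}
\begin{proof}
By \eqref{eq:core} and Chernoff's bound, with high probability every vertex of a piece has $(1+o(1))t/2$ edges in the core, of which at most $t/100$ are out-edges of the orientation. Restrict the biadjacency matrix of the piece to the light vertices. Split it into three matrices: the core edges oriented one way, those oriented the other way, and the edges outside the core. The norm of a nonnegative matrix is at most the geometric mean of its largest row and column sums. So the total norm is at most $(2/\sqrt{200}+1/2+o(1))t$, which is less than $3/4$ of the valency. The claim follows by multiplying $j$ of these matrices.
\end{proof}

Let $H$ be an expander, with degrees $d_H(u)$. Let $Q$ be its normalised biadjacency matrix, whose entry at an edge $uv$ is $(d_H(u)d_H(v))^{-1/2}$. Put $z(u)=(d_H(u)/(p|EH|))^{1/2}$, and let $z_a$ be the restriction of $z$ to $VH\cap U_a$. Any two values of $z$ are within a factor $20$ of each other. For a piece on the labels $a,b$, let $Q_{ab}$ be the matrix with rows $VH\cap U_a$ and columns $VH\cap U_b$ which equals $8mQ$ on the edges of the core and is zero elsewhere. Its entries are $O(1/t)$.

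We need two inequalities from \cite{tropp}.
\begin{itemize}
\item Suppose that independent positive semidefinite $n\times n$ matrices have norms at most $R$, and the expectation of their sum has norm at most $\mu$. Then the sum has norm above $(1+\eps)\mu$ with probability at most $n\exp(-\eps^2\mu/3R)$.
\item Suppose that a matrix with at most $n$ rows and columns has independent centred entries bounded by $R$, whose variances sum to at most $s$ in each row and column. Then its norm exceeds $\eps$ with probability at most $2n\exp(-\eps^2/(2s+R\eps))$.
\end{itemize}

\begin{lemma}\label{lem:gap}
With high probability, for every expander and every piece, $\|z_a\|=1+O(\eps)$, $Q_{ab}z_b=(1+O(\eps))z_a$ entrywise, and
$$\|Q_{ab}-z_az_b^T\|\leq1-\Omega(\lambda^{-2}).$$
\end{lemma}
\begin{proof}
The first two statements follow from Chernoff's bound and \eqref{eq:core}. Let $Q_0$ be $Q$ minus its leading singular component, so that $Q_0(u,v)=Q(u,v)-pz(u)z(v)$. Since $H$ has conductance $\Omega(1/\lambda)$, Cheeger's inequality \cite[Chapter 2]{chung} gives $\|Q_0\|\leq1-\gamma$ for some $\gamma=\Theta(\lambda^{-2})$. Each row and column of $Q_0$ has squared norm $O(1/d)$.

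Let $Q_1$ consist of the columns of $p^{-1/2}Q_0$ indexed by $U_b$. Then $Q_1Q_1^T$ is a sum, over the cells, of independent positive semidefinite matrices of norm $\preceq1/d$. Its expectation has norm at most $(1-\gamma)^2$. So with high probability $\|Q_1\|\leq1-\gamma+O(\eps)$.

Given $U_b$, the cells are still independent, and each vertex lies in $U_a$ with probability at most $p/(1-p)$. The same argument applied to the rows of $Q_1$ shows that the submatrix of $p^{-1}Q_0$ on $U_a\times U_b$ has norm at most $1-\gamma+O(\eps)$. This submatrix is $Q_2-z_az_b^T$, where $Q_2$ is the corresponding submatrix of $p^{-1}Q$.

Finally, condition on all the labellings. By \eqref{eq:core}, $\mathbb EQ_{ab}=(1+O(\eps))Q_2$ entrywise. As $Q_2$ is nonnegative with bounded norm, $\|\mathbb EQ_{ab}-Q_2\|=O(\eps)$. The second inequality above, with $R,s=O(1/t)$, gives $\|Q_{ab}-\mathbb EQ_{ab}\|\leq\eps$ with high probability.
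\end{proof}

We now fix an outcome of Construction \ref{con:pieces} for which all the preceding conclusions hold, in every labelling. Let $\ell$ be a multiple of $4$ within $4$ of $\lambda^4$. A \emph{route} of length $r$ is a sequence of labels $a_0,\ldots,a_r$ together with a piece on each pair $a_{j-1}a_j$.

\begin{lemma}\label{lem:bridge}
Fix an expander $H$ and a route of length $r$, where $\ell\leq r\leq3\ell$. For all $x\in VH\cap U_{a_0}$ and $y\in VH\cap U_{a_r}$ there is a random walk in $H$ from $x$ to $y$ along the route, called a \emph{bridge}, with the following properties.
\begin{enumerate}
\item Each interior vertex takes any given value with probability $O(1/t)$.
\item Suppose that bridges are run between a random collection of pairs, in which each vertex occurs at most $L$ times in expectation. Then at each step, any given edge is used $O(L/t)$ times in expectation.
\end{enumerate}
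\end{lemma}
\begin{proof}
Write $z_j$ for $z_{a_j}$, and $Q^{i,j}$ for the product of the matrices of the route from $a_i$ to $a_j$. By Lemma \ref{lem:gap}, $Q^{i,j}z_j=(1+O(\ell\eps))z_i$ entrywise, and similarly for the transpose. In particular all row and column sums of $Q^{i,j}$ are $O(1)$. We claim that
\begin{equation}\label{eq:mix}
Q^{i,j}(u,v)=(1+o(1))z(u)z(v)\qquad\text{if }j-i\geq\ell/3.
\end{equation}
Write row $u$ of $Q^{i,k}$ as $z(u)z_k+w_k$. Then $\la w_k,z_k\ra=O(\ell\eps)z(u)$, so Lemma \ref{lem:gap} gives
$$\|w_{k+1}\|\leq(1-\Omega(\lambda^{-2}))\|w_k\|+O(\ell\eps)z(u).$$
Since $\|w_i\|=O(1)$, $z(u)\geq1/N$ and $\lambda^2\ell\eps=o(1)$, we get $\|w_k\|=o(z(u))$ for $k-i\geq\ell/7$. The same holds for column $v$ of $Q^{k,j}$. Taking the inner product at $k=\lfloor(i+j)/2\rfloor$ proves \eqref{eq:mix}.

Choose a walk from $x$ to $y$ with probability proportional to the product of the matrix entries along it. If $r-j\geq\ell/3$, then by \eqref{eq:mix} its $j$th edge is $uv$ with probability
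$$(1+o(1))\,Q^{0,j-1}(x,u)\,Q^{j-1,j}(u,v)\,z(v)/z(x)=O\big(Q^{0,j-1}(x,u)/t\big).$$
Summing over $u$ gives (1), and summing over the starting points $x$ gives (2). For the remaining steps we argue in the same way from $y$.
\end{proof}

\section{Switches}\label{sec:switch}

We introduce $t_{h,o}$ \emph{colours} for each pair $(h,o)$. Each of them will receive a perfect matching from every piece $(h,o,ab)$, and these matchings together form a $2$-factor of $\Gamma$. A switch merges two cycles of one colour without harming a second colour. Its zigzag shape is adapted from the absorbers and comparators of \cite{montgomery,HMMP}.

\begin{construction}\label{con:switch}
Let $\rho=\ell/2$, and take a cycle with vertices $x_j$, $j\in\mathbb Z/\ell\mathbb Z$. Colour the edge $x_jx_{j+1}$ red if $j$ is even and blue if $j$ is odd. Join $x_j$ to $x_{-j}$ by a red path of length $\ell$ for $1\leq j\leq\rho-2$, and by a blue path of length $\ell$ for $1\leq j\leq\rho-1$. All interior vertices of these \emph{connectors} are new. The result is a bipartite graph with fewer than $\ell^2$ vertices, called a \emph{switch}. To \emph{flip} it is to interchange the two colours on the original cycle.
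\end{construction}

\begin{lemma}\label{lem:flip}
The blue edges of a switch form a path. The red edges form a path $R_1$ from $x_0$ to $x_{\rho-1}$, together with the edge $R_2=x_\rho x_{\rho+1}$. Suppose that the red and blue edges lie in edge-disjoint red and blue $2$-factors, with $R_1$ and $R_2$ in different red cycles. Then a flip merges these two cycles, and leaves the vertex sets of all other red cycles and of all blue cycles unchanged.
\end{lemma}
\begin{proof}
Using edges of the cycle and connectors alternately, the blue path visits $x_0,x_{-1},x_1,x_2,x_{-2},\ldots,x_\rho$, and $R_1$ visits $x_0,x_1,x_{-1},x_{-2},x_2,\ldots,x_{\rho-1}$. A flip has the effect of the reflection $j\mapsto-j$. So the blue path is replaced by a path with the same vertices and the same ends. The red paths are replaced by a path from $x_0$ to $x_{\rho+1}$ and the edge $x_\rho x_{\rho-1}$, which together cover the same vertices as before.
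\end{proof}

\begin{construction}\label{con:zones}
Give the vertices of a switch distinct \emph{positions} strictly between $0$ and $4\ell^2$, as follows. Give $x_\rho$ and $x_{\rho+1}$ the positions $2\ell$ and $2\ell+1$. Number $R_1$ consecutively, starting with $3\ell$ at $x_0$. Give the interior vertices of the blue connectors larger positions, so that adjacent vertices always have opposite parity.

A \emph{stage} is an interval of $4\ell^2+1$ labels beginning at an even label, and we identify these labels with the positions $0,\ldots,4\ell^2$. A \emph{zone} consists of $\lceil\lambda^{15}\rceil$ successive stages, each beginning at the last label of the one before. Choose $2\lceil\lambda^3\rceil$ disjoint zones, half of \emph{kind} $1$ and half of kind $2$. They use $O(\lambda^{26})=o(q)$ labels.

For each zone of kind $o$, require $O_o$ to pass through the zone in increasing order. For each stage of this zone, require $O_{3-o}$ to contain the sequence of labels of the blue path. For each cycle these requirements are disjoint paths that alternate in parity and use $o(q)$ labels, so they can be met. Take the closing edges outside all zones.

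For each $(h,o)$, distribute its colours evenly among the zones of kind $o$. Within a zone, give these colours distinct \emph{helpers} from among the colours of $(h,3-o)$.
\end{construction}

Fix $h$ and a zone of kind $o$. The \emph{red pieces} of a stage are the pieces $(h,o,ab)$ on its consecutive labels. Its \emph{blue pieces} are the pieces $(h,3-o,ab)$ along the blue path. No piece is red or blue for more than one stage of any zone.

Perfect matchings of a colour $c$ in successive red pieces form disjoint paths, the \emph{strands} of $c$. A \emph{switch of $c$} is a switch whose vertices have the labels given by their positions in some stage, whose red edges have colour $c$, and whose blue edges have the colour of the helper of $c$. It \emph{links} the strands containing $R_1$ and $R_2$.

\begin{proposition}\label{prop:link}
We can choose edge-disjoint perfect matchings, for the colours of the zone in its red pieces and for their helpers in its blue pieces, so that each colour of the zone has vertex-disjoint switches whose links form a connected graph on its strands.
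\end{proposition}
\begin{proof}
We treat the stages in order. At the start of a stage, the strands of each colour end at the vertices of $U_0$, where subscripts now denote positions. The links made so far partition $U_0$ into \emph{classes}, which initially are singletons. Let $\Phi$ be the sum, over the colours, of the number of classes minus one. Initially $\Phi\leq N^2$. Put $\delta=\lambda^{-13}$. It suffices to complete each stage so that $\Phi$ is multiplied by at most $1-\delta/64$, since then $\Phi=0$ after the last stage.

\emph{Candidates.} Independently for each colour $c$ and each $v\in U_1$, with probability $\delta$ we carry out the following steps.
\begin{enumerate}
\item Choose a uniform neighbour $y\in U_0$ of $v$ in the first red piece.
\item Walk forward from $v$ by uniform steps in the red pieces, until the walk is at a vertex $w$ of some expander $H$. Give up if this has not happened by position $\ell$.
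\item Choose $y'\in VH\cap U_0$ and $x_0\in VH\cap U_{3\ell}$ uniformly. Choose the cycle of a switch as a bridge from $x_0$ to itself, and then choose each connector as a bridge. Use the red pieces for red edges and the blue pieces for blue edges.
\item Choose bridges in the red pieces from $w$ to $x_\rho$ and from $y'$ to $x_0$.
\end{enumerate}
The switch has no repeated vertex, since its positions are distinct. It comes with two red \emph{leads}, from $y$ to $x_\rho$ and from $y'$ to $x_0$. If the second lead is disjoint from the first lead and from $R_2$, we call the whole configuration a \emph{candidate}.

Since the pieces are regular, the walks of one colour in steps (1) and (2) use each vertex at most $\delta$ times and each edge $O(\delta/t)$ times in expectation. The sets $VH\cap U_a$ have the same size up to a constant factor, by Lemma \ref{lem:gap}. Hence each vertex is chosen as $y'$ or $x_0$ only $O(\delta\ell)$ times in expectation. Apply Lemma \ref{lem:bridge}(2), first to the cycles and then to the other bridges. We find that, in expectation, the candidates of one colour use
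\begin{equation}\label{eq:load}
\text{each vertex $O(\delta\ell)$ times, and each edge $O(\delta\ell/t)$ times.}
\end{equation}

A candidate \emph{survives} if it shares no vertex with another candidate of its colour and no edge with any other candidate. A candidate has size $O(\ell^2)$, and the zone has fewer than $t$ colours. So by \eqref{eq:load} and independence, a given candidate survives with probability $1-O(\delta\ell^3)\geq1/2$.

\emph{Progress.} Let $A\neq U_0$ be a class of the colour $c$. For $v\in U_1$ let $\mu_v$ be the smaller of the proportions of its neighbours in the first red piece that lie inside and outside $A$. Adding to $A$ the vertices with most of their neighbours in $A$ gives a cut of size $\Delta\sum\mu_v$, where $\Delta$ is the valency of that piece. The piece is robust, so $\sum\mu_v\geq1/2$.

Let $p_v\leq\delta$ be the probability that $v$ produces a candidate of colour $c$ with exactly one of $y,y'$ in $A$. By Lemmas \ref{lem:hit} and \ref{lem:bridge}(1), with probability $1-o(1)$ steps (2)--(4) are completed with no collision at a positive position. These steps are independent of $y$. Hence $p_v\geq\delta\mu_v/2$.

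Choose a set of vertices $v$ over which the sum $s$ of the $p_v$ lies between $\delta/4$ and $2\delta$. By inclusion--exclusion, one of them produces such a candidate that also survives with probability at least $s/2-s^2\geq\delta/16$. If $j$ classes are each linked to another class, the number of classes falls by at least $j/2$. So the expected new value of $\Phi$ is at most $(1-\delta/32)\Phi$. By Markov's inequality, it is at most $(1-\delta/64)\Phi$ with probability at least $\delta/64$.

\emph{Completion.} Let $J$ be a red or blue piece of the stage, of valency $\Delta$. The surviving candidates of each colour meet $J$ in a matching, and these matchings are edge-disjoint. We claim that with high probability they are all thin.

It suffices to bound the three counts in the definition of thinness using all candidates of a colour, surviving or not. These are independent, and each has at most two edges in $J$. By \eqref{eq:load}, the expectation of each count is $O(\delta\ell)=o(1)$ times the permitted value. So by Chernoff's bound, the condition on the neighbours of a given vertex fails with probability $\exp(-\Omega(\Delta))$. Each condition on a given $S'\in\F(J)$ fails with probability $\exp(-\Omega(|\partial_JS'|/\Delta))$. Lemma \ref{lem:approx}(1) now proves the claim.

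Fix an outcome in which $\Phi$ decreases as required and all the matchings are thin. The zone has at most $2\Delta/\lambda^3$ colours. So in each piece Lemma \ref{lem:complete} extends the matchings to edge-disjoint perfect matchings. In a blue piece we give these to the helpers. The red matchings contain the leads, so each surviving switch does link the strands through $y$ and $y'$. Switches in different stages are vertex-disjoint, since they avoid the first and last positions.
\end{proof}

\section{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $O_1$ and $O_2$ from Construction \ref{con:zones} and the pieces from Proposition \ref{prop:regular}. Apply Proposition \ref{prop:link} to every labelling and every zone. What remains of each piece is a regular bipartite graph, and by K\"onig's theorem it splits into perfect matchings. Give one of these to each colour of $(h,o)$ that has no matching in this piece yet. If $d$ is odd, one matching is left over in each of the $q/2$ pieces whose target was increased, and together with $M_0$ these form a perfect matching of $\Gamma$. All other edges are now partitioned into $\lfloor d/2\rfloor$ colour classes.

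Consider a colour $c$. Its edges outside the closing piece form disjoint paths covering $V\Gamma\setminus Z$. Each of these paths meets every label, and so contains exactly one strand of $c$. The matching in the closing piece supplies one more edge at each end of each path, and two edges at each vertex of $Z$. Thus the colour class is a $2$-factor. It has at most one edge inside $Z$, so each of its cycles contains a strand.

Go through the switches of $c$ one at a time, and flip a switch whenever its paths $R_1$ and $R_2$ lie in different cycles. By Lemma \ref{lem:flip} and the connectivity of the links, the result is a Hamilton cycle, and the cycles of the helper keep their vertex sets. All the switches, over all colours, are pairwise edge-disjoint, so a flip does not disturb any other switch. We can therefore treat the colours in turn, and a colour that has become a Hamilton cycle remains one. This gives a Hamilton decomposition of $\Gamma$.
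\end{proof}

\begin{thebibliography}{99}

\bibitem{walecki}
B.~Alspach, The wonderful Walecki construction, Bull. Inst. Combin. Appl. 52 (2008), 7--20.

\bibitem{paley}
B.~Alspach, D.~Bryant and D.~Dyer, Paley graphs have Hamilton decompositions, Discrete Math. 312 (2012), 113--118.

\bibitem{BDMP}
B.~Bedert, N.~Dragani\'c, A.~M\"uyesser and M.~Pavez-Sign\'e, The Lov\'asz conjecture holds for moderately dense Cayley graphs, arXiv:2603.08675.

\bibitem{BJ}
D.~Brada\v{c} and O.~Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043.

\bibitem{BD}
D.~Bryant and M.~Dean, Vertex-transitive graphs that have no Hamilton decomposition, J. Combin. Theory Ser. B 114 (2015), 237--246.

\bibitem{BHMS}
D.~Bryant, S.~Herke, B.~Maenhaut and B.~R.~Smith, Hamilton decompositions of line graphs, arXiv:2012.00988.

\bibitem{CGGHK}
K.~Censor-Hillel, M.~Ghaffari, G.~Giakkoupis, B.~Haeupler and F.~Kuhn, Tight bounds on vertex connectivity under sampling, ACM Trans. Algorithms 13 (2017).

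\bibitem{CHM}
D.~Christofides, J.~Hladk\'y and A.~M\'ath\'e, Hamilton cycles in dense vertex-transitive graphs, J. Combin. Theory Ser. B 109 (2014), 34--72.

\bibitem{CHS}
M.~Christoph, Z.~Hunter and B.~Sudakov, Thinning and sprinkling: from robust sampling to almost Hamiltonicity, arXiv:2609.30165.

\bibitem{chung}
F.~R.~K.~Chung, Spectral Graph Theory, American Mathematical Society, Providence, 1997.

\bibitem{CGH}
S.~M.~Cioab\u{a}, K.~Guo and W.~H.~Haemers, The chromatic index of strongly regular graphs, arXiv:1810.06660.

\bibitem{DGLP}
A.~Devillers, M.~Giudici, C.~H.~Li and C.~E.~Praeger, Primitive decompositions of Johnson graphs, arXiv:0712.1622.

\bibitem{GR}
C.~Godsil and G.~Royle, Algebraic Graph Theory, Springer, New York, 2001.

\bibitem{HMMP}
J.~Hyde, N.~Morrison, A.~M\"uyesser and M.~Pavez-Sign\'e, Spanning trees in pseudorandom graphs via sorting networks, arXiv:2311.03185.

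\bibitem{KS}
D.~R.~Karger and C.~Stein, A new approach to the minimum cut problem, J. ACM 43 (1996), 601--640.

\bibitem{KSz}
J.~Koml\'os and E.~Szemer\'edi, Topological cliques in graphs II, Combin. Probab. Comput. 5 (1996), 79--90.

\bibitem{KO1}
D.~K\"uhn and D.~Osthus, Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments, Adv. Math. 237 (2013), 62--146.

\bibitem{KO2}
D.~K\"uhn and D.~Osthus, Hamilton decompositions of regular expanders: applications, J. Combin. Theory Ser. B 104 (2014), 1--27.

\bibitem{McD}
C.~McDiarmid, On the method of bounded differences, in: Surveys in Combinatorics 1989, Cambridge University Press, 1989, 148--188.

\bibitem{montgomery}
R.~Montgomery, Spanning trees in random graphs, Adv. Math. 356 (2019), 106793.

\bibitem{tropp}
J.~A.~Tropp, User-friendly tail bounds for sums of random matrices, Found. Comput. Math. 12 (2012), 389--434.

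\end{thebibliography}
\end{document}
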